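\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\rd{\mathrm{d}}
\def\cN{\mathcal{N}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\cG{\mathcal{G}}
\def\cW{\mathcal{W}}
\def\fg{\mathfrak{g}}
\def\one{\mathbf{1}}
\def\bw{\mathbf{w}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Law}{Law}

\title{A Brownian criterion for the Bernoulli property of skew products over hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

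\begin{document}
\maketitle

\begin{abstract}
We consider skew products $T_\phi(x,y)=(Tx,K_{\phi(x)}y)$, where $T$ is a mixing hyperbolic map with a Gibbs measure, $\phi$ is an aperiodic H\"older cocycle of zero mean and $(K_t)$ is an arbitrary ergodic flow. We give a necessary and sufficient condition for $T_\phi$ to be Bernoulli. It concerns Brownian motion along the orbits of $(K_t)$ and involves neither the base nor the cocycle. The condition holds whenever orbit segments of length $R$ can be matched by time shifts of total variation $o(R/\log R)$, and the power of the logarithm is optimal. This covers all ergodic translation flows, all Kochergin and Arnold flows, and all flows of finite rank. We also show that horocycle flows give Bernoulli skew products, while the Cartesian square of a horocycle flow on a compact quotient does not. Thus zero entropy of the fiber is not sufficient.
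\end{abstract}

\tableofcontents

\section{Introduction}

A measure preserving system is Bernoulli if it is isomorphic to an independent process. For partially hyperbolic systems this property depends in a delicate way on the dynamics in the center direction. Weakly mixing isometric extensions of Bernoulli systems are Bernoulli \cite{Ru78}, and so are exponentially mixing volume preserving diffeomorphisms \cite{DKRH}. Much less is known when the center is not isometric and mixing is slow. The standard test case is a skew product
\begin{equation}\label{eq:skew}
T_\phi(x,y)=(Tx,K_{\phi(x)}y)
\end{equation}
with a hyperbolic base $T$ and a flow $(K_t)$ in the fiber. Cocycles with nonzero mean are studied in \cite{KRV,DQ}, and $PSL_2(\R)$-valued cocycles with a nonzero exponent in \cite{Dou}.

If $\phi$ has zero mean, the fiber coordinate performs a recurrent walk along an orbit of the flow. Fibers of positive entropy then lead to $K$ systems which are not Bernoulli \cite{Kal,Ru88,DDKN}. For zero entropy fibers, Burton and Shields \cite{BS} found Bernoulli examples in the measurable category. Dong and Kanigowski \cite{DK} proved the Bernoulli property for \emph{quasi-elliptic} flows with a regular generating partition, which include almost every translation flow and the $C^1$ reparametrizations of linear flows on $\T^2$. Recently Nowak \cite{No} proved it for Kochergin flows with exponent $\gamma<1/2$ over almost every rotation.

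The setting of this paper is the following:
\begin{itemize}
\item the base is a topologically mixing subshift of finite type $(\Sigma_A,\sigma)$ with the Gibbs measure $\mu$ of a H\"older potential (mixing is necessary, since the base is a factor);
\item the cocycle $\phi:\Sigma_A\to\R$ is H\"older, has zero mean and is aperiodic (Definition \ref{def:ap});
\item the fiber $(K_t,N,\nu)$ is any ergodic flow on a standard probability space.
\end{itemize}
We show that the Bernoulli property of the skew product $\sigma_\phi$ on $(\Sigma_A\times N,\mu\times\nu)$ is a property of the flow alone. We identify this property and then decide it for several classes of flows.

\subsection{Main results}

Let $d\le 1$ be a separable metric which induces the Borel structure of $N$. The definitions below do not depend on its choice (see Section \ref{sec:flows}).

\begin{definition}\label{def:de}
For $T>0$ and $y,y'\in N$ let
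$$
V_T(y,y'):=\inf\ \E\,\frac1T\int_0^T d(K_{B_t}y,K_{B'_t}y')\,\rd t,
$$
where the infimum is over all couplings of two standard Brownian motions $B,B'$. The flow is \emph{diffusively elliptic} if $\inf_T\iint V_T\,\rd\nu\,\rd\nu=0$.
\end{definition}

The two Brownian motions need not be Brownian with respect to a common filtration. Our constructions use this freedom.

\begin{theorem}\label{main-1}
In the setting above, $\sigma_\phi$ is Bernoulli if and only if $(K_t)$ is diffusively elliptic. In particular, if $\sigma_\phi$ is Bernoulli for one choice of $(\Sigma_A,\mu,\phi)$, then it is Bernoulli for every choice.
\end{theorem}

Next we give a geometric sufficient condition, which is a quantitative form of the loosely Kronecker property. A \emph{step function} is a right-continuous piecewise constant function with finitely many jumps, and $\Var$ denotes total variation.

\begin{definition}\label{def:lk}
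Let $U(R,\epsilon)$ be the set of pairs $(y,y')$ for which there is a step function $F:[0,R]\to\R$ with
$$
|F(0)|\le R,\qquad \Var F\le\frac{\epsilon R}{\log R},\qquad \int_0^R d(K_sy,K_{s+F(s)}y')\,\rd s<\epsilon R.
$$
The flow is \emph{log-Kronecker} if $\limsup_{R\to\infty}(\nu\times\nu)(U(R,\epsilon))>0$ for every $\epsilon>0$.
\end{definition}

Quasi-ellipticity requires a matching of almost all pairs by a constant shift $F=o(R)$. Here a positive proportion of pairs is enough, and the shift may drift by nearly $R/\log R$.

\begin{theorem}\label{main-2}
\begin{itemize}
\item[(a)] Every ergodic log-Kronecker flow is diffusively elliptic.
\item[(b)] For every $\theta<1$, statement (a) becomes false if $\log R$ is replaced by $(\log R)^\theta$ in Definition \ref{def:lk}.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:ex}
The skew product $\sigma_\phi$ is Bernoulli if the ergodic flow $(K_t)$ is
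\begin{itemize}
\item[(1)] quasi-elliptic in the sense of \cite{DK}, or
\item[(2)] of positive local rank (for instance of finite rank), or
\item[(3)] a special flow over an interval exchange transformation which is ergodic for Lebesgue measure, under a roof function $0<\psi\in L^1(\T)$ with
\begin{equation}\label{eq:dini}
\omega_\psi(\delta):=\sup_{|t|\le\delta}\int_\T|\psi(x+t)-\psi(x)|\,\rd x=o\Big(\frac1{\log(1/\delta)}\Big).
\end{equation}
\end{itemize}
Case (3) contains every ergodic translation flow, every H\"older reparametrization of a minimal linear flow on $\T^2$, and, over every irrational rotation, the Arnold flows and the Kochergin flows of every exponent $\gamma\in(0,1)$.
\end{corollary}

So Corollary \ref{cor:ex} contains the main theorems of \cite{DK} and \cite{No}. Our last theorem concerns horocycle flows, which were proposed as fibers in \cite{KRV}.

\begin{theorem}\label{main-3}
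Let $\Gamma$ be a lattice in $SL_2(\R)$ and let $(h_t)$ be the horocycle flow on $\Gamma\backslash SL_2(\R)$, with Haar measure.
\begin{itemize}
\item[(a)] If $K_t=h_t$, then $\sigma_\phi$ is Bernoulli.
\item[(b)] If $\Gamma$ is cocompact and $K_t=h_t\times h_t$, then $\sigma_\phi$ is $K$ but not Bernoulli.
\end{itemize}
\end{theorem}

The flow in (b) is real analytic, mixing and of zero entropy. By means of Markov partitions \cite{Bo}, all the results hold for \eqref{eq:skew} when $T$ is a mixing Anosov diffeomorphism, or a diffeomorphism restricted to a mixing basic set, with a Gibbs measure. We do not treat periodic cocycles. We also do not decide the rates which lie between the two parts of Theorem \ref{main-2}.

The proofs draw on several earlier ideas. The use of the local limit theorem to match unstable sets comes from \cite{DK}, and repeated corrections of the Birkhoff sums appear in \cite{No}. Our couplings are dyadic, in the spirit of L\'evy's construction of Brownian motion and of \cite{KMT}. The passage from a positive proportion of matched pairs to almost all of them is a nesting argument of the kind used in \cite{Ru78,ORW}. Theorem \ref{main-3} parallels Ratner's theorems that the horocycle flow is loosely Bernoulli and its square is not \cite{Ra78,Ra79}, and it rests on the same geometry of nearby horocycles. The negative results use an induction on scales, as in \cite{Kal,Ra79}.

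\section{Preliminaries}

The letters $C$ and $c$ denote positive constants which may change from line to line.

\subsection{Couplings}

We write $\|P-Q\|$ for the total variation distance, which is the least probability of disagreement in a coupling of $P$ and $Q$. For laws on $\R$ we write $\cW_1$ for the least value of $\E|X-Y|$ in a coupling; it is attained by the monotone coupling. We freely glue couplings along a common marginal and choose optimal couplings measurably in parameters \cite[Chapter 1 and Corollary 5.22]{Vi}. Gaussian laws satisfy
\begin{equation}\label{eq:gauss}
\|\cN(a,v)-\cN(a',v')\|\le\frac{|a-a'|}{\sqrt v}+\frac{|v-v'|}{\min(v,v')}.
\end{equation}
Let $L^*$ be the maximal local time of a Brownian motion on $[0,T]$. For every Borel set $A$, possibly depending on the path,
\begin{equation}\label{eq:loc}
|\{t\le T:B_t\in A\}|\le L^*|A|,\qquad\text{and}\qquad \E (L^*)^2\le CT
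\end{equation}
(see \cite{BY} for the moment bound).

\subsection{Flows}\label{sec:flows}

Let $F$ be a step function on $[0,R]$ and put $f(s)=s+F(s)$. Let $E_F$ be the set of $s\in[0,R]$ such that $f(s)>f(u)$ for all $u\in[0,s)$. The running maximum of $f$ increases by at most $|E_F|$ plus the sum of the positive jumps, and by at least $f(R)-f(0)$. Hence
\begin{equation}\label{eq:inj}
|E_F|\ge R-\Var F,\qquad f\text{ is injective and measure preserving on }E_F.
\end{equation}

Let $d_1,d_2$ be two metrics as in the introduction. By Lusin's theorem, for every $\epsilon>0$ there are $\delta\in(0,1)$ and a set $Z$ with $\nu(Z)>1-\epsilon$ on which $d_1<\delta$ implies $d_2<\epsilon$. So for random points $Y,Y'$ of law $\nu$, the quantity $\E d_2(Y,Y')$ is small when $\E d_1(Y,Y')$ is small, uniformly over couplings. This shows that Definition \ref{def:de} does not depend on the metric. The same holds for Definition \ref{def:lk}: by \eqref{eq:inj} and the ergodic theorem for $\one_Z$, we have $U_{d_1}(R,\epsilon\delta)\subset U_{d_2}(R,C\epsilon)$ up to a set of measure $o(1)$ as $R\to\infty$.

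By \cite{Va} we may therefore assume, unless another metric is specified, that $(N,d)$ is compact and the flow is continuous. Then
$$
\kappa(u):=\sup\{d(K_ty,y):y\in N,\ |t|\le u\}\to0\quad\text{as }u\to0.
$$
By ergodicity and the spectral theorem,
\begin{equation}\label{eq:heat}
\E f(K_{B_t}\,\cdot\,)\to\int f\,\rd\nu\quad\text{in }L^2(\nu)\text{ as }t\to\infty,\qquad f\in L^2(\nu).
\end{equation}

A \emph{Brownian coupling} consists of a pair $(y,y')$ of law $\nu\times\nu$ and two processes $B,B'$ on $[0,\infty)$, each of which is a Brownian motion independent of $(y,y')$. We write $Y_t=K_{B_t}y$ and $Y'_t=K_{B'_t}y'$. Both points have law $\nu$.

\begin{lemma}\label{lem:concat}
If $(K_t)$ is diffusively elliptic, then for every $\delta>0$ there is a Brownian coupling with $\E d(Y_t,Y'_t)\le\delta$ for all large $t$.
\end{lemma}

\begin{proof}
Choose $\tau$ with $\iint V_\tau\le\delta/4$. Since $V_\tau$ satisfies the triangle inequality,
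$$
V_\tau(y,y')\le\int V_\tau(y,z)\,\rd\nu(z)+\int V_\tau(z,y')\,\rd\nu(z).
$$
So $V_\tau$ has mean at most $\delta/2$ under every coupling of $\nu$ with itself. On successive intervals of length $\tau$, use an optimal coupling for the current pair of points. The resulting function $e(t)=\E d(Y_t,Y'_t)$ has average at most $\delta$ on every interval of length $\tau$. Now delay this construction by a uniform random time in $[0,\tau]$, during which the motions are independent. The expected distance at a time $t\ge\tau$ becomes the average of $e$ on $[t-\tau,t]$.
\end{proof}

Both negative results will follow from the next lemma.

\begin{lemma}\label{lem:obstr}
Let $Z_1\supset Z_2\supset\cdots$ be measurable subsets of $N\times N$, each containing a set of the form $\{d<\delta\}$. Let $T_i\uparrow\infty$ and $\sum e_i<\infty$. Suppose that in every Brownian coupling
\begin{itemize}
\item[(i)] in each time interval of length $T_i$, the expected proportion of time which $(Y_t,Y'_t)$ spends in $Z_i\setminus Z_{i+1}$ is at most $e_i$;
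\item[(ii)] the probability that $(Y_t,Y'_t)\in Z_i$ for some $t\le T_i$ tends to $0$.
\end{itemize}
Then $(K_t)$ is not diffusively elliptic.
\end{lemma}

\begin{proof}
Choose $j$ with $\sum_{i\ge j}e_i<1/8$. For $i<n$, the interval $[0,T_n]$ is covered by at most $2T_n/T_i$ intervals of length $T_i$. So in every Brownian coupling the expected proportion of $[0,T_n]$ spent in $Z_j$ is at most $1/4+o(1)$. This is incompatible with the conclusion of Lemma \ref{lem:concat}.
\end{proof}

\subsection{Cocycles over subshifts of finite type}

\begin{definition}\label{def:ap}
The cocycle $\phi$ is \emph{aperiodic} if it is not a.e.\ equal to $a+u-u\circ\sigma+bq$ with $a\in\R$, $b>0$, $u$ measurable and $q$ integer valued.
\end{definition}

Cohomologous cocycles give isomorphic skew products. So we may assume that $\phi(x)$ depends only on $(x_i)_{i\le1}$ \cite[Proposition 1.2]{PP}. Then $S_n:=\sum_{j<n}\phi\circ\sigma^j$ depends only on $(x_i)_{i\le n}$. For a \emph{past} $p=(x_i)_{i\le0}$, let $\mu_p$ be the conditional law of the \emph{future} $(x_i)_{i\ge1}$. There are $C_0>0$ and $\lambda<1$ with the following standard properties \cite{Bo,PP}.
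\begin{itemize}
\item[(G1)] If $p,p'$ agree in their last $r\ge1$ symbols, then $\|\mu_p-\mu_{p'}\|\le C_0\lambda^r$, and along a common future the two values of $S_n$ differ by at most $C_0\lambda^r$ for all $n$.
\item[(G2)] The laws of $(x_i)_{i>r}$ under $\mu_p$ and under $\mu$ are at distance at most $C_0\lambda^r$. Cylinders of length $r$ have $\mu$-measure at most $C_0\lambda^r$.
\end{itemize}

\subsection{Limit theorems for conditional measures}

The asymptotic variance $\varrho^2$ of $\phi$ is positive. Replacing $(\phi,K_t)$ by $(\phi/\varrho,K_{\varrho t})$ does not change $\sigma_\phi$, and by Brownian scaling it does not affect Definition \ref{def:de}. So we assume $\varrho=1$. We use two known results.
\begin{itemize}
\item[(G3)] (Berry--Esseen bound \cite{CP,GH}.) Under $\mu$, the distribution function of $S_n/\sqrt n$ is uniformly within $Cn^{-1/2}$ of the standard Gaussian one, and $\int S_n^2\,\rd\mu\le Cn$.
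\item[(G4)] (Mixing local limit theorem \cite{GH}, \cite[Section 3]{DK}, \cite[Section 3.1]{No}.) For a.e.\ $p$, every cylinder $\mathcal C$ and every compact interval $I$,
$$
\sqrt n\,\mu_p\big(\sigma^nx\in\mathcal C,\ S_n\in k\sqrt n+I\big)\to\mu(\mathcal C)\,|I|\,\frac{e^{-k^2/2}}{\sqrt{2\pi}},
$$
uniformly for $k$ in compact sets.
\end{itemize}

\begin{lemma}\label{lem:w1}
For every past $p$ we have $\cW_1(\Law_{\mu_p}S_n,\cN(0,n))\le Cn^{1/4}$.
\end{lemma}

\begin{proof}
The distance $\cW_1$ is the $L^1$ distance between distribution functions. For $S_n/\sqrt n$ under $\mu$, use (G3) on $[-n^{1/4},n^{1/4}]$ and Chebyshev's inequality outside. This gives $Cn^{-1/4}$, which proves the claim for $\mu$. By (G2) with $r=\lceil n^{1/4}\rceil$ and (G1), the sums under $\mu_p$ and $\mu$ can be coupled so that they differ by at most $Cr$, except on an event of probability $C_0\lambda^r$, where they differ by at most $Cn$.
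\end{proof}

\begin{lemma}\label{lem:llt}
Fix $\xi>0$ and $r\ge1$, and let $\Xi$ be uniform on $[-\xi,\xi]$ and independent of $x$. As $n\to\infty$,
$$
\sup_p\Big\|\Law_{\mu_p}\big(S_n+\Xi,(x_{n+i})_{i>-r}\big)-\cN(0,n)\otimes\Law_\mu\big((x_i)_{i>-r}\big)\Big\|\to0.
$$
\end{lemma}

\begin{proof}
Let $p$ be as in (G4). The joint density of $S_n+\Xi$ and the word $(x_{n-r+1},\dots,x_n)$ at $(t,w)$ equals
$$
(2\xi)^{-1}\mu_p\big(|S_n-t|\le\xi,\ (x_{n-r+1},\dots,x_n)=w\big).
$$
After rescaling $t$ by $\sqrt n$, (G4) and Scheff\'e's lemma give convergence in total variation for this pair. By (G1), adding the symbols after time $n$ costs at most $C_0\lambda^r$. So the upper limit of the distance at $p$ is at most $C_0\lambda^r$. The distance is nondecreasing in $r$, so this upper limit is $0$.

If two pasts agree in their last $k$ symbols, then by (G1) the corresponding laws are within $C_0\lambda^k(1+1/\xi)$ for all $n\ge r$. The pasts in (G4) are dense, so the convergence is uniform.
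\end{proof}

\section{Coupling the cocycle with Brownian motion}

Strong invariance principles approximate $S_n$ by a Brownian motion with an error which grows with $n$. Since the fiber is arbitrary, we need an error smaller than a given $\epsilon$, but only at most times. We also need to read the symbols of $x$ from the Brownian path.

\begin{proposition}\label{prop:coupling}
Let $\epsilon\in(0,1/2)$ and $r\ge1$. There are $\ell\in\N$ and a map $\bw$ from $\R$ to words of length $r+\ell$, whose level sets are intervals, such that the following holds for arbitrarily large $m$. There is $J\subset\N$ such that the intervals $(a,a+\ell]$, $a\in J$, are disjoint subsets of $(0,m]$ of total length at least $(1-\epsilon)m$. Moreover, for every $p$, one can couple $x\sim\mu_p$ with a Brownian motion $B$ on $[0,m]$ so that the expected proportion of good $a\in J$ is at least $1-\epsilon$. Here $a$ is \emph{good} if, with $H_a:=B_{a+\ell}-B_a$,
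\begin{itemize}
\item[(1)] $|S_a-B_a|\le\epsilon$;
\item[(2)] $(x_{a-r+1},\dots,x_{a+\ell})=\bw(H_a)$;
\item[(3)] the level set of $\bw$ containing $H_a$ has length at most $\epsilon$.
\end{itemize}
\end{proposition}

We will double the length of the coupling repeatedly. The next lemma prevents the error at the endpoint from accumulating.

\begin{lemma}\label{lem:end}
Let $n$ be large and $m=n+\lceil n^{5/6}\rceil$. Let $(x_1,\dots,x_n)\sim\mu_p$ be coupled with a continuous process $\tilde B$ on $[0,n]$ whose law is within $\eta$ of Wiener measure. Put $D=S_n-\tilde B_n$. Then one can extend the sequence to $(x_1,\dots,x_m)\sim\mu_p$ and construct a Brownian motion $B$ on $[0,m]$ such that $\E|S_m-B_m|\le2m^{1/3}$ and
\begin{equation}\label{eq:end}
\PP\big(B|_{[0,n]}\ne\tilde B\big)\le\eta+\E\min(1,n^{-5/12}|D|)+Cn^{-1/12}.
\end{equation}
\end{lemma}

\begin{proof}
Put $h=m-n$ and $s=m^{1/3}$. Sample $x_{n+1},\dots,x_m$ from their conditional law given $(x_i)_{i\le n}$, using new randomness. Lemma \ref{lem:w1}, applied conditionally, gives $G\sim\cN(0,h)$, independent of $((x_i)_{i\le n},\tilde B)$, with $\E|S_m-S_n-G|\le Cm^{1/4}$. It also gives $G'\sim\cN(0,m)$ with $\E|S_m-G'|\le Cm^{1/4}$. Let $Z\sim\cN(0,1)$ be independent of everything else and put
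$$
X:=\sqrt{1-s^2/m}\;G'+sZ\sim\cN(0,m).
$$
Then $\E|X-S_m|\le2m^{1/3}$, and
$$
X-\tilde B_n=D+G+sZ+\Delta,
$$
where $\Delta$ does not involve $Z$ and $\E|\Delta|\le Cm^{1/4}$.

Condition on everything except $Z$. By \eqref{eq:gauss}, deleting $\Delta$ changes the law of $(\tilde B,X-\tilde B_n)$ by at most $\E|\Delta|/s\le Cn^{-1/12}$. Given $((x_i)_{i\le n},\tilde B)$, the variable $D+G+sZ$ has law $\cN(D,h+s^2)$, which is within $\min(1,|D|/\sqrt h)+s^2/h$ of $\cN(0,h)$.

Extend $\tilde B$ to $[0,m]$ by a Brownian bridge ending at $X$. We have shown that the distance from its law to Wiener measure is at most the right side of \eqref{eq:end}. The two laws have the same marginal at time $m$, so their distance is the mean distance between their conditional laws given the endpoint. Coupling these conditional laws optimally gives $B$, with $B_m=X$ almost surely.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coupling}]
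Let $\ell$ be large and $g=\lceil\epsilon\ell/4\rceil$. Constants may depend on $\epsilon$ and $r$. The symbol $o(1)$ refers to $\ell\to\infty$ and is uniform in $p$.

\emph{The map $\bw$.} For an admissible word $w$ of length $r+\ell$, let $s(w)$ be the value of $S_\ell$ at some point with $(x_{1-r},\dots,x_\ell)=w$. Order the words by $s(w)$, and cut $\R$ into consecutive intervals whose $\cN(0,\ell)$-measures are the $\mu$-measures of these words. This defines $\bw$. If $H\sim\cN(0,\ell)$, then $\bw(H)$ is distributed according to $\mu$. The coupling of $H$ and $s(\bw(H))$ is monotone, so by (G1) and Lemma \ref{lem:w1},
\begin{equation}\label{eq:word}
\E|s(\bw(H))-H|\le C\ell^{1/4}.
\end{equation}
An interval longer than $\epsilon$ which meets $[-A\sqrt\ell,A\sqrt\ell]$ has Gaussian measure at least $c(A)/\sqrt\ell$. By (G2) it is not a level set when $\ell$ is large. So $H$ satisfies (3) with probability $1-o(1)$.

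\emph{The scales.} Put $n_0=g+\ell$, $J_0=\{g\}$ and
$$
m_k=n_k+\lceil n_k^{5/6}\rceil,\qquad n_{k+1}=2m_k,\qquad J_{k+1}=J_k\cup(m_k+J_k).
$$
For large $\ell$ we have $\ell|J_k|/m_k=(\ell/n_0)\prod_{i\le k}(n_i/m_i)\ge1-\epsilon$ for all $k$. We will construct, for every $p$, a coupling on $[0,m_k]$ with
\begin{equation}\label{eq:ind}
\E|S_{m_k}-B_{m_k}|\le2m_k^{1/3},
\end{equation}
in which the expected proportion of $a\in J_k$ that are not good is at most $e_k$, where
\begin{equation}\label{eq:ek}
e_0=o(1),\qquad e_{k+1}\le e_k+Cm_k^{-1/12}.
\end{equation}
Since $m_k\ge2^k\ell$, this gives $\sup_ke_k=o(1)$ and proves the proposition.

\emph{The first step.} By Lemma \ref{lem:llt} with $\xi=\epsilon$, we can couple $x$ with a Brownian motion $\tilde B$ on $[0,n_0]$ so that, with probability $1-o(1)$,
$$
S_g+\Xi=\tilde B_g,\qquad (x_{g-r+1},\dots,x_{n_0})=\bw(H),\quad\text{where }H=\tilde B_{n_0}-\tilde B_g.
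$$
On this event $|S_{n_0}-\tilde B_{n_0}|\le\epsilon+C_0+|s(\bw(H))-H|$. By \eqref{eq:word}, Lemma \ref{lem:end} gives the coupling for $k=0$, with $e_0=o(1)$.

\emph{The inductive step.} Write $m=m_k$ and $u=m^{5/6}$. Use the coupling of level $k$ for the past $p$, and then use it again for the past $(x_i)_{i\le m}$. This gives $(x_1,\dots,x_{2m})\sim\mu_p$ and Brownian motions $B^1,B^2$ on $[0,m]$, with $B^2$ independent of $((x_i)_{i\le m},B^1)$. Let $D_1=S_m-B^1_m$. Put $\tilde B=B^1$ on $[0,m]$ and
$$
\tilde B_{m+t}=B^1_m+B^2_t+D_1\min(t/u,1),\qquad 0\le t\le m.
$$
The last term shifts the increment of $B^2$ over $[0,u]$ by $D_1$. It changes neither the bridge over $[0,u]$ nor the later increments. So by \eqref{eq:gauss} and \eqref{eq:ind}, the law of $\tilde B$ is within $\E|D_1|/\sqrt u\le2m^{-1/12}$ of Wiener measure.

For $t\ge u$ we have $\tilde B_{m+t}=S_m+B^2_t$. Hence $\E|S_{2m}-\tilde B_{2m}|\le2m^{1/3}$, and $m+a$ is good for $\tilde B$ whenever $a\ge u$ is good in the second coupling. At most $u/g$ elements of $J_k$ are smaller than $u$, which is a proportion at most $Cm^{-1/6}$. Lemma \ref{lem:end} with $n=2m$ now gives \eqref{eq:ind} at level $k+1$, together with \eqref{eq:ek}.
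\end{proof}

\section{Very weak Bernoulli property}

\subsection{VWB property for skew products}

A finite partition $\cR$, with associated process $(\cR_j)$, is \emph{very weak Bernoulli} (VWB) if for every $\epsilon>0$ there is $n$ with the following property. For two independent pasts $(\cR_j)_{j\le0}$, the conditional laws of $(\cR_1,\dots,\cR_n)$ can be coupled so that the expected proportion of disagreements, averaged over the pasts, is less than $\epsilon$. Every finite partition of a Bernoulli system is VWB. Conversely, a system is Bernoulli if an increasing sequence of VWB partitions generates it. See \cite{Or,OW}.

Put $y_j=K_{S_j}y$. The \emph{states} $\omega_j=((x_{j+i})_{i\le0},y_j)$ form a stationary Markov chain, and $\omega_j$ determines $\omega_{j-1}$. For states $\omega=(p,y)$ and $\omega'=(p',y')$ let
$$
D_n(\omega,\omega'):=\inf\ \E\,\frac1n\sum_{j=1}^n\big(\one_{x_j\ne x'_j}+d(y_j,y'_j)\big),
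$$
where the infimum is over couplings of $\mu_p$ and $\mu_{p'}$.

\begin{proposition}\label{prop:vwb}
The skew product $\sigma_\phi$ is $K$. It is Bernoulli if and only if $\inf_n\E D_n(\omega,\omega')=0$, where $\omega,\omega'$ are independent and have the stationary law.
\end{proposition}

\begin{proof}
Let $f$ be a continuous function of the state and $\bar f(y)=\int f(p,y)\,\rd\mu$. By Lemma \ref{lem:llt} and uniform continuity, $\E(f(\omega_n)\mid\omega_0)-\E\bar f(K_{B_n}y)\to0$ uniformly. By \eqref{eq:heat}, $\E(f(\omega_n)\mid\omega_0)$ tends to a constant in $L^2$. So the increasing $\sigma$-algebras $\sigma(\omega_j)$, which generate, have trivial intersection. This is the $K$ property.

Let $\cQ$ be a finite partition of $N$ and $\cR_j=(x_j,\cQ(y_j))$. Fix $\xi>0$. Comparing each $S_j$ with the nearest point of $\xi\Z$, we see that, given $x$, the entropy of $(\cQ(y_j))_{1\le j\le n}$ is at most
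$$
\Big(\frac2\xi\max_{j\le n}|S_j|+3\Big)\log|\cQ|+n\sup_{|t|\le\xi}H_\nu(K_t\cQ\mid\cQ).
$$
The first term has mean $o(n)$, and the supremum tends to $0$ with $\xi$. So $h(\sigma_\phi,\cR)=h_\mu(\sigma)$, and therefore
$$
H\big(\cR_1,\dots,\cR_n\mid(\cR_j)_{j\le0}\big)=nh_\mu(\sigma)=H(\cR_1,\dots,\cR_n\mid\omega_0).
$$
Since $(\cR_j)_{j\le0}$ is a function of $\omega_0$, the two conditional laws of $(\cR_1,\dots,\cR_n)$ coincide. Thus $\cR$ is VWB if and only if the condition of the proposition holds with $\one_{\cQ(y_j)\ne\cQ(y'_j)}$ in place of $d(y_j,y'_j)$.

If $\sigma_\phi$ is Bernoulli, apply this to partitions $\cQ$ of small diameter. Conversely, assume the condition. The points $y_j,y'_j$ have law $\nu$, so by Lusin's theorem every $\cR$ as above is VWB. Now let $\cQ$ increase to the partition into points.
\end{proof}

\subsection{Proof of Theorem \ref{main-1}}

Fix $\epsilon\in(0,1/2)$, choose $r$ with $C_0\lambda^r\le\epsilon$, and take $\ell,\bw$ from Proposition \ref{prop:coupling}.

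\emph{Suppose that the flow is diffusively elliptic.} If $\nu$ is carried by a fixed point or a periodic orbit, then $\sigma_\phi$ is a weakly mixing isometric extension of a Bernoulli system, so it is Bernoulli by \cite{Ru78}. By ergodicity we may therefore assume that almost every orbit is free.

Take the coupling of Lemma \ref{lem:concat} with a small $\delta$. Let $a$ be a large time and let $H_a,H'_a$ be the increments of $B,B'$ over $[a,a+\ell]$. The following limits are in probability as $\delta\to0$, uniformly in large $a$. By uniform continuity, $\sup_{|u|\le A}d(K_uY_a,K_uY'_a)\to0$ for every $A$. Since also $d(Y_{a+\ell},Y'_{a+\ell})\to0$, we get $d(K_{H_a}Y_a,K_{H'_a}Y_a)\to0$. For all $A,\zeta>0$ the function
$$
z\mapsto\inf\{d(K_uz,K_vz):|u|,|v|\le A,\ |u-v|\ge\zeta\}
$$
is positive $\nu$-a.e., and $Y_a$ has law $\nu$. Hence $H_a-H'_a\to0$. The map $\bw$ has finitely many discontinuities. So we can fix $\delta$ such that for all large $a$, with probability at least $1-\epsilon$,
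\begin{equation}\label{eq:fw}
\bw(H_a)=\bw(H'_a),\qquad\sup_{|u|\le\ell\|\phi\|_\infty+1}d(K_uY_a,K_uY'_a)\le\epsilon.
\end{equation}

Let $m$ be large, as in Proposition \ref{prop:coupling}. Choose independent stationary pasts $p,p'$, independent of the Brownian coupling. Sample $x$ given $(p,B)$, and $x'$ given $(p',B')$, according to that proposition. Given the two initial states, $x$ and $x'$ have laws $\mu_p$ and $\mu_{p'}$.

Suppose that $a\in J$ is good on both sides and that \eqref{eq:fw} holds. Then $x$ and $x'$ agree on $(a-r,a+\ell]$. For $a<j\le a+\ell$ we have $y_j=K_uY_a$ and $y'_j=K_{u'}Y'_a$, where $u=S_j-B_a$ and $u'=S'_j-B'_a$. By (G1), $|u-u'|\le3\epsilon$, so $d(y_j,y'_j)\le\epsilon+\kappa(3\epsilon)$. Hence $\E D_m\le\kappa(3\epsilon)+10\epsilon$ for large $m$, and $\sigma_\phi$ is Bernoulli by Proposition \ref{prop:vwb}.

\emph{Suppose that $\sigma_\phi$ is Bernoulli.} The function $D_n$ satisfies the triangle inequality, so the proof of Lemma \ref{lem:concat} applies to the chain $(\omega_j)$. For every $\delta>0$ it gives a coupling of the futures of two independent stationary states with
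$$
\PP(x_j\ne x'_j)+\E d(y_j,y'_j)\le\delta\quad\text{for all large }j.
$$
Choose $A$ with $\PP(\sup_{t\le\ell}|B_t|>A-1)\le\epsilon$. If $\delta$ is small, then for all large $a$, with probability at least $1-\epsilon$,
\begin{equation}\label{eq:bw}
x=x'\text{ on }(a-r,a+\ell],\qquad\sup_{|u|\le A}d(K_uy_a,K_uy'_a)\le\epsilon.
\end{equation}

Sample $B$ given $(p,x)$, and $B'$ given $(p',x')$, according to Proposition \ref{prop:coupling}. Then resample both paths inside each interval $[a,a+\ell]$, $a\in J$, keeping the endpoints and using the same new Brownian bridge for both. Each of $B,B'$ is a Brownian motion independent of $(y,y')$.

If $a$ is good on both sides and \eqref{eq:bw} holds, then $H_a,H'_a$ lie in the same level set of $\bw$, so $|H_a-H'_a|\le\epsilon$. Therefore $|(B_t-S_a)-(B'_t-S'_a)|\le3\epsilon$ on $[a,a+\ell]$. If moreover $|B_t-B_a|\le A-1$, then $d(Y_t,Y'_t)\le\epsilon+\kappa(3\epsilon)$. Hence $\iint V_m\le\kappa(3\epsilon)+10\epsilon$ for large $m$, and the flow is diffusively elliptic. \qed

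\section{Proof of Theorem \ref{main-2}(a)}

\subsection{Notation and setup}

We say that $(\alpha,\delta)$ is \emph{admissible at time $\tau$} if there is a function $\Phi\ge0$ with $\int\Phi\,\rd\nu\le\delta$ and
$$
V_\tau(y,y')\le\alpha+\Phi(y)+\Phi(y')\qquad\text{for all }y,y'.
$$
The pair $(1,0)$ is admissible at every time. Our aim is to lower $\alpha$ while keeping $\delta$ small.

Define $V_T(y,b;y',b')$ like $V_T(y,y')$, but with Brownian bridges from $0$ to $b$ and from $0$ to $b'$. We will repeatedly use the following remark. Suppose that the values of two Brownian motions (or bridges) on an equally spaced grid have been coupled in any way. Fill in the gaps with optimal couplings of bridges, independently given the grid values. The result is a coupling of the two processes, and its cost is the expected average of the costs of the gaps.

\begin{lemma}\label{lem:bridge}
Let $(\alpha,\delta)$ be admissible at time $\tau$, and let $T=k\tau$ with $k\in\N$. There is $\Psi\ge0$ with $\int\E\Psi(y,B_T)\,\rd\nu(y)\le\delta+Ck^{-1/2}$ and
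$$
V_T(y,b;y',b')\le\alpha+\Psi(y,b)+\Psi(y',b').
$$
\end{lemma}

\begin{proof}
We construct the two bridges in $k$ successive pieces of duration $\tau$. Suppose that $i$ pieces have been constructed, and put $j=k-i$. The next increment of the first bridge has law $\cN((b-B_{i\tau})/j,\tau(1-1/j))$. By \eqref{eq:gauss}, the law of the next piece is within
$$
t_i:=\frac{|b-B_{i\tau}|}{j\sqrt\tau}+\frac2j
$$
of Wiener measure. Define $t'_i$ likewise. Take two Brownian pieces which are coupled optimally for $V_\tau(Y_{i\tau},Y'_{i\tau})$, and couple each of them optimally in total variation with the corresponding piece of the bridge. The cost of this step is at most $\alpha+\Phi(Y_{i\tau})+\Phi(Y'_{i\tau})+t_i+t'_i$. So we can take
$$
\Psi(y,b)=\frac1k\sum_{i<k}\E\big(\Phi(K_{B_{i\tau}}y)+t_i\mid B_T=b\big).
$$
For $b\sim\cN(0,T)$ we have $\E t_i\le3j^{-1/2}$, which gives the bound on the mean of $\Psi$.
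\end{proof}

\subsection{Construction of the matching}

The next lemma makes one Brownian path equal to a given function of another at most times. The loss is the same at each dyadic scale, and this is the source of the logarithm in Definition \ref{def:lk}.

\begin{lemma}\label{lem:levy}
Let $F$ be a step function on $\R$ and $f(s)=s+F(s)$. Let $\beta_t=\beta_0+B_t$, $t\in[0,T]$, where $\beta_0$ is independent of $B$ and has density at most $\Lambda$. For every $n$ there is a process $\beta'$ which, given $(\beta_0,\beta_T)$, is a Brownian bridge from $f(\beta_0)$ to $f(\beta_T)$, and has the following property. On each dyadic interval $[s,t]\subset[0,T]$ of length $2^{-n}T$, the difference $\beta'-\beta$ is affine, and
$$
\PP\big(\beta'_s=f(\beta_s),\ \beta'_t=f(\beta_t)\big)\ge1-3n\Lambda\Var F.
$$
\end{lemma}

\begin{proof}
Let $F$ have jumps $J_j$ at the points $s_j$. Let $\fg$ be the density of $\cN(z,v)$. We claim that
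\begin{equation}\label{eq:push}
\|f_*\cN(z,v)-\cN(f(z),v)\|\le\sum_j|J_j|\,\fg(s_j).
\end{equation}
Start with the translation by $F(z)$ and insert the jumps one at a time, in order of increasing distance from $z$. Inserting the jump at $s_j$ changes the map only on the half-line $I_j$ which starts at $s_j$ and points away from $z$. There one translation is replaced by another, which differs from it by $|J_j|$. The function $\fg\one_{I_j}$ has variation $2\fg(s_j)$, so the density of the image changes by at most $2|J_j|\fg(s_j)$ in $L^1$. This proves \eqref{eq:push}.

Now run L\'evy's midpoint construction for $\beta$ and $\beta'$ together, starting from their endpoints. Let $[s,t]$ be a dyadic interval with midpoint $u$, and put $v=(t-s)/4$. Given the earlier generations, the values $\beta_u$ and $\beta'_u$ must be Gaussian with variance $v$ and means $(\beta_s+\beta_t)/2$ and $(\beta'_s+\beta'_t)/2$. Couple them so as to maximize the probability that $\beta'_u=f(\beta_u)$, independently for the different intervals of a generation. After $n$ generations, fill in each interval with the same bridge for both paths. Both processes then have the required laws.

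Suppose that $\beta'=f(\beta)$ at $s$ and $t$. By \eqref{eq:push} with $z=(\beta_s+\beta_t)/2$ and by \eqref{eq:gauss}, the conditional probability that $\beta'_u\ne f(\beta_u)$ is at most
$$
\sum_j|J_j|\Big(\fg(s_j)+v^{-1/2}\,\one\{s_j\text{ lies between }\beta_s\text{ and }\beta_t\}\Big).
$$
This bound depends only on $\beta$. The mean of $\fg(s_j)$ is the density of $\beta_u$ at $s_j$, which is at most $\Lambda$. The indicator has mean at most $\Lambda\E|\beta_t-\beta_s|\le2\Lambda\sqrt v$. So the probability that the endpoints are matched and the midpoint is not is at most $3\Lambda\Var F$. Sum this over the $n$ ancestors of a given interval.
\end{proof}

We now show that a pair in $U(R,\epsilon)$ gives a definite saving over Lemma \ref{lem:bridge}.

\begin{lemma}\label{lem:gain}
For $\epsilon\in(0,1/100)$ there are $c_\epsilon\in(0,1)$ and $R_\epsilon$ with the following property. Let $(\alpha,\delta)$ be admissible at time $\tau$, with $\alpha\ge30\epsilon$. Let $R\ge R_\epsilon$, and let $T=k\tau\in[\epsilon^2R^2/2,\epsilon^2R^2]$ with $k\in\N$. Then there is $\Psi\ge0$ with $\int\E\Psi(y,B_{3T})\,\rd\nu(y)\le\delta+Ck^{-1/2}$ and
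$$
V_{3T}(y,b;y',b')\le\alpha+\Psi(y,b)+\Psi(y',b')-c_\epsilon\one\big\{(y,y')\in U(R,\epsilon),\ |b|,|b'|\le R\big\}.
$$
\end{lemma}

\begin{proof}
Couple the values of the two bridges at times $T$ and $2T$ in any way, and apply Lemma \ref{lem:bridge} to each of the three gaps. This gives the inequality without its last term, with a function $\Psi$ which does not depend on the coupling.

Now let $(y,y')\in U(R,\epsilon)$ and $|b|,|b'|\le R$. Take $F$ from Definition \ref{def:lk} and extend it by constants to $\R$. Apply Lemma \ref{lem:levy} with $\beta_0$ uniform on $[0,R]$ and $n=\lceil3\log_2R\rceil\le5\log R$. Each dyadic interval $[s,t]$ of generation $n$ has length at most $1/R$, and both its endpoints are matched with probability at least $1-15\epsilon$. The density of $\beta_s$ is at most $1/R$, and $\PP(\beta_s\notin[0,R])\le\sqrt T/R\le\epsilon$. Hence
$$
\E\,d(K_{\beta_s}y,K_{f(\beta_s)}y')\le2\epsilon.
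$$
If both endpoints are matched and $u\in[s,t]$, then $|\beta_u-\beta_s|$ and $|\beta'_u-\beta'_s|$ are bounded by $|\beta_u-\beta_s|+|F(\beta_t)-F(\beta_s)|$. This has mean at most $2R^{-1/2}$. So $\E\,d(K_{\beta_u}y,K_{\beta'_u}y')\le18\epsilon$ for all $u\in[0,T]$, if $R$ is large.

By \eqref{eq:inj}, the event $\{\beta_0,\beta_T\in E_F\}$ has probability at least $1-3\epsilon$. Let $\pi$ be the law of $(\beta_0,\beta_T)$ given this event. Then
\begin{equation}\label{eq:mid}
\int V_T\big(K_uy,\,v-u;\ K_{f(u)}y',\,f(v)-f(u)\big)\,\rd\pi(u,v)\le20\epsilon.
\end{equation}
By \eqref{eq:inj} again, both $\pi$ and $(f\times f)_*\pi$ have density at most $2/(\epsilon R^2)$, and both are supported in $[-3R,3R]^2$. By scaling, the values of either bridge at times $T,2T$ have joint density at least $c(\epsilon)/R^2$ on this square. So we can couple these values in such a way that, on an event of probability $c'(\epsilon)>0$, they are $(u,v)$ and $(f(u),f(v))$ with $(u,v)\sim\pi$.

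On this event use \eqref{eq:mid} for the middle gap, in place of the bound of Lemma \ref{lem:bridge}, which is at least $30\epsilon$. The total bound decreases by at least $c_\epsilon:=3\epsilon c'(\epsilon)$.
\end{proof}

\subsection{Concluding the proof}

In the situation of Lemma \ref{lem:gain}, put $t_i=3Ti$. Fix $y,y'$ and take any coupling of two Brownian motions, with increments $b_i,b'_i$ over $[t_i,t_{i+1}]$. Keep the grid values and fill in the gaps anew. This gives
\begin{multline}\label{eq:main}
V_{3Tn}(y,y')\le\alpha+\bar\Phi(y)+\bar\Phi(y')\\
-\frac{c_\epsilon}n\sum_{i<n}\PP\big((Y_{t_i},Y'_{t_i})\in U(R,\epsilon),\ |b_i|,|b'_i|\le R\big).
\end{multline}
Here $\bar\Phi(y)=\frac1n\sum_{i<n}\E\Psi(Y_{t_i},b_i)$ depends neither on $y'$ nor on the coupling, and $\int\bar\Phi\,\rd\nu\le\delta+Ck^{-1/2}$. Note also that $\PP(|b_i|,|b'_i|\le R)\ge1-6\epsilon^2\ge1/2$.

Let $(K_t)$ be log-Kronecker. Call $\alpha\ge0$ \emph{attainable} if, for every $\delta>0$, the pair $(\alpha,\delta)$ is admissible at some time. Let $\alpha_*\le1$ be the infimum of the attainable numbers. It suffices to show that $\alpha_*=0$. Suppose that $\alpha_*>0$. Fix $\epsilon<\alpha_*/100$, and fix $\gamma>0$ such that $(\nu\times\nu)(U(R,\epsilon))>\gamma$ for arbitrarily large $R$.

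Let $\alpha$ be attainable, and let $(\alpha,\delta)$ be admissible at time $\tau$. Take one of these $R$ so large that Lemma \ref{lem:gain} applies with $Ck^{-1/2}\le\delta$. The set $U(R,\epsilon)$ is open, so it contains finitely many disjoint rectangles $A_j\times A'_j$ of total measure at least $\gamma$. For independent $B,B'$ we get
$$
\PP\big((Y_t,Y'_t)\in U(R,\epsilon)\big)\ge\gamma-\Phi_t(y)-\Phi_t(y'),
$$
where $\Phi_t(y)$ is the sum of $|\PP(K_{B_t}y\in A)-\nu(A)|$ over all the sides $A$ of these rectangles. By \eqref{eq:heat}, $\int\Phi_t\,\rd\nu\to0$ as $t\to\infty$. So \eqref{eq:main} shows that $(\alpha-c_\epsilon\gamma/2,3\delta)$ is admissible at time $3Tn$ for large $n$.

Thus $\max(\alpha-c_\epsilon\gamma/2,0)$ is attainable whenever $\alpha$ is. This contradicts $\alpha_*>0$. \qed

\section{Proof of Theorem \ref{main-3}}

Let $G=SL_2(\R)$ act on the right on $X=\Gamma\backslash G$, and put
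$$
h_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad h^-_\zeta=\begin{pmatrix}1&0\\\zeta&1\end{pmatrix},\qquad a_L=\begin{pmatrix}L^{1/2}&0\\0&L^{-1/2}\end{pmatrix}.
$$
Then $a_Lh_sa_L^{-1}=h_{Ls}$ and $a_Lh^-_\zeta a_L^{-1}=h^-_{\zeta/L}$. By Theorem \ref{main-1} and Proposition \ref{prop:vwb}, we only have to decide whether the two flows are diffusively elliptic.

\subsection{The horocycle flow}

Here the saving obtained at time $\tau$ will be only of order $1/\log\tau$. We can obtain it at so many scales that the sum of the savings diverges.

Let $N$ be $X$, or its one-point compactification if $X$ is not compact. Then $d(y,yg)\to0$ uniformly in $y$ as $g\to I$. Fix $\epsilon\in(0,1/100)$ and a compact set $\Omega\subset X$ with $\nu(\Omega)\ge1-\epsilon$. Constants in this subsection may depend on $\epsilon$ and $\Omega$.

\begin{lemma}\label{lem:horo}
There is $A\ge1$ such that the following holds for large $R$ and $L=8AR\log R/\epsilon$. If $y,y'\in\Omega_L:=\Omega a_L^{-1}$, then there are $s,s'\in[-AL,AL]$ with
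$$
(yh_{s+u},y'h_{s'+u})\in U(R,\epsilon)\qquad\text{for all }u\in[0,R].
$$
\end{lemma}

\begin{proof}
The products $h_sh^-_\zeta h_{-s'}$ with $\zeta\ne0$ parametrize the open set of matrices with nonzero lower left entry. For any $z,z'\in X$, some $g$ with $z'=zg$ lies in this set, since otherwise $\Gamma$ would be conjugate to a triangular group. By compactness there is $A$ such that for all $z,z'\in\Omega$ we have $z'h_{s'}=zh_sh^-_\zeta$ with $|s|,|s'|,|\zeta|\le A$. Applying this to $ya_L$ and $y'a_L$, we get
$$
y'h_{s'}=yh_sh^-_\zeta,\qquad|s|,|s'|\le AL,\quad|\zeta|\le A/L.
$$
Let $F_0(v)=\zeta v^2/(1-\zeta v)$. Multiplying matrices gives
$$
y'h_{s'+v+F_0(v)}=yh_{s+v}\begin{pmatrix}1-\zeta v&0\\\zeta&(1-\zeta v)^{-1}\end{pmatrix}.
$$
The last matrix tends to $I$ as $R\to\infty$, uniformly for $v\in[0,2R]$. On this interval $F_0$ is monotone and $|F_0|\le8AR^2/L=\epsilon R/\log R$. So a fine step approximation of $v\mapsto F_0(u+v)$ satisfies Definition \ref{def:lk}.
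\end{proof}

Suppose that $(\alpha,\delta)$ is admissible at a large time $\tau$ and that $\alpha\ge30\epsilon$. Put
$$
k=\lceil\log^4\tau\rceil,\qquad T=k\tau,\qquad R=\sqrt T/\epsilon,\qquad n=2\lceil L^2/(3T)\rceil,\qquad\tau'=3Tn,
$$
with $L$ as in Lemma \ref{lem:horo}. Then $2L^2\le\tau'\le4L^2$, and
\begin{equation}\label{eq:tau}
2\tau\le\tau'\le\tau\log^7\tau.
\end{equation}

Let $y,y'\in\Omega_L$ and take $s,s'$ from the lemma. Since $|s'-s|\le2AL$, we can couple $B,B'$ on $[0,\tau'/2]$ so that the event
$$
B'_{\tau'/2}-B_{\tau'/2}=s'-s,\qquad|B_{\tau'/2}|\le L
$$
has probability at least $c$. After time $\tau'/2$ give both motions the same new increments. On the above event, for every $t\in[3\tau'/4,\tau']$, we have $B_t\in[s,s+R]$ with conditional probability at least $cR/L\ge c/\log\tau$. In that case $(Y_t,Y'_t)\in U(R,\epsilon)$. So \eqref{eq:main} gives, for all $y,y'\in N$,
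$$
V_{\tau'}(y,y')\le\alpha+\bar\Phi(y)+\bar\Phi(y')-\gamma(\tau)\one_{\Omega_L}(y)\one_{\Omega_L}(y'),\qquad\gamma(\tau):=\frac c{\log\tau}.
$$
The product of the indicators is at least $1-\one_{\Omega_L^c}(y)-\one_{\Omega_L^c}(y')$, and $\nu(\Omega_L^c)\le\epsilon$. Therefore
\begin{equation}\label{eq:step}
\Big(\alpha-\gamma(\tau),\ \delta+\frac C{\log^2\tau}+\epsilon\gamma(\tau)\Big)\quad\text{is admissible at time }\tau'.
\end{equation}

Let $\tau_0$ be large and $\tau_{j+1}=\tau_j'$. By \eqref{eq:tau}, $\log\tau_j\ge\log\tau_0+j\log2$ and $\log\tau_j=O(j\log j)$. Hence
$$
\sum_j\frac C{\log^2\tau_j}\le\epsilon,\qquad\sum_j\gamma(\tau_j)=\infty.
$$
Start with $(1,0)$ at time $\tau_0$ and apply \eqref{eq:step} until $\alpha<30\epsilon$. This takes finitely many steps. The numbers $\gamma(\tau_j)$ used have sum at most $1$, so at the end $\delta\le2\epsilon$. Thus $\iint V_\tau\le34\epsilon$ for some $\tau$. This proves (a).

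\subsection{The Cartesian square}

Now $X$ is compact and $N=X\times X$. The elements $h_s$ and $a_L$ act diagonally. Let $O\subset G$ be the set of matrices whose entries differ from those of $I$ by less than $1/10$. For $g=(g_1,g_2)\in G^2$ let
$$
I(g):=\{s\in\R:\ h_{-s}gh_{s'}\in O\times O\text{ for some }s'\in\R\}.
$$
The same $s'$ has to serve both coordinates, and this is very restrictive. Given $L\ge1$, write $\hat g=a_L^{-1}ga_L$.

\begin{lemma}\label{lem:mob}
If $g\in O\times O$ and $|I(g)|\ge L$, then $\|\hat g_i\|\le C$ and $\|\hat g_1-\hat g_2\|\le C/L$.
\end{lemma}

\begin{proof}
Let $g_i=\left(\begin{smallmatrix}a_i&b_i\\c_i&d_i\end{smallmatrix}\right)$, so that $\hat g_i=\left(\begin{smallmatrix}a_i&b_i/L\\Lc_i&d_i\end{smallmatrix}\right)$. The first row of $h_{-s}g_ih_{s'}$ is
$$
\big(a_i-sc_i,\ (a_i-sc_i)s'+b_i-sd_i\big).
$$
So for $s\in I(g)$ we have $|sc_i|\le1/5$ and $s'=sd_i/(a_i-sc_i)+O(1)$ for $i=1,2$. Comparing the two expressions for $s'$ gives
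$$
|u-sv|\le C/|s|,\qquad\text{where }u=d_1a_2-d_2a_1,\quad v=d_1c_2-d_2c_1.
$$
Choose $s_1,s_2\in I(g)$ with $L/8\le|s_1|\le|s_2|$ and $|s_1-s_2|\ge L/8$. Then $|c_i|\le C/L$ and $|v|\le C/(L|s_1|)\le C/L^2$, and hence $|u|\le C/L$. Since $a_i=1/d_i+O(1/L)$, the bound on $u$ gives $d_1-d_2=O(1/L)$ and $a_1-a_2=O(1/L)$. The bound on $v$ then gives $c_1-c_2=O(1/L^2)$.
\end{proof}

Put $M=L^{1/40}$. For a large constant $C_1$, let $\cG_L(y,y')$ be the set of $g\in G^2$ with
$$
y'=yg,\qquad\|\hat g_i\|\le C_1M^2,\qquad\|\hat g_1-\hat g_2\|\le C_1M^2/L.
$$

\begin{lemma}\label{lem:count}
\begin{itemize}
\item[(a)] The set of pairs with $\cG_L(y,y')\ne\emptyset$ has $\nu\times\nu$-measure at most $CL^{-1/2}$.
\item[(b)] For $y$ outside a set of measure $CL^{-1/2}$, we have $\#\cG_L(y,y')\le4$ for every $y'$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z_i,z'_i\in G$ represent $y_ia_L,y'_ia_L$ in a fixed bounded fundamental domain. By comparison of volumes, $\Gamma$ has $O(t^2)$ elements of norm at most $t$.

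(a) Given $z_1,z'_1$, there are $O(M^4)$ possibilities for $\hat g_1$. We have $\|\hat g_1^{-1}\hat g_2-I\|\le CM^4/L$. So, given also $z_2$ and $\hat g_1$, the point $\Gamma z'_2=\Gamma z_2\hat g_2$ lies in a set of measure at most $CM^4/L$. The total is at most $CM^8/L$.

(b) If $g,k\in\cG_L(y,y')$, then $\hat g_i\hat k_i^{-1}=z_i^{-1}\gamma_iz_i$ with $\gamma_i\in\Gamma$. Inversion is linear on $SL_2$, so
\begin{equation}\label{eq:conj}
\|\gamma_i\|\le CM^4,\qquad\|z_1^{-1}\gamma_1z_1-z_2^{-1}\gamma_2z_2\|\le CM^4/L.
\end{equation}
If $\#\cG_L(y,y')>4$, we can choose $g,k$ so that one of the $\gamma_i$, say $\gamma_1$, is not $\pm I$. By discreteness, the traceless part of $\gamma_1$ has norm at least $c$. For traceless $\xi$ of norm one, the differential of $z\mapsto z^{-1}\xi z$ vanishes nowhere. By compactness, the preimage of a ball of radius $\eta$ under this map meets the fundamental domain in measure at most $C\eta$, uniformly in $\xi$. So for fixed $\gamma_1,\gamma_2,z_2$, the set of $z_1$ satisfying \eqref{eq:conj} has measure at most $CM^4/L$. There are $O(M^{16})$ pairs $(\gamma_1,\gamma_2)$, and $M^{20}/L=L^{-1/2}$.
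\end{proof}

We apply Lemma \ref{lem:obstr}. For $L=2^i$ put
$$
Z_i=\{(y,yg):y\in N,\ g\in O\times O,\ |I(g)|\ge L\},\qquad T_i=ML^2.
$$
Each $Z_i$ contains a neighborhood of the diagonal. Suppose that $|s|,|s'|\le ML$ and that $(yh_s,y'h_{s'})\in Z_i$, with corresponding element $\tilde g\in O\times O$. By Lemma \ref{lem:mob}, $g=h_s\tilde gh_{-s'}$ belongs to $\cG_L(y,y')$, provided $C_1$ is large. Moreover $s\in I(g)$ and $|I(g)|=|I(\tilde g)|$.

Take any Brownian coupling and an interval $[t_0,t_0+T_i]$. By Doob's inequality, both motions stay within $ML$ of their values at $t_0$, except with probability $2/M$. With $t_0=0$, Lemma \ref{lem:count}(a) now gives condition (ii).

For condition (i), recall that $Y_{t_0}$ has law $\nu$. By Lemma \ref{lem:count}(b), the following holds outside an event of probability $C/M$. Whenever $(Y_t,Y'_t)\in Z_i\setminus Z_{i+1}$, the displacement $B_t-B_{t_0}$ belongs to one of at most four sets $I(g)$, each of measure less than $2L$. By \eqref{eq:loc}, the expected proportion of such times is at most
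$$
C/M+CL/\sqrt{T_i}\le CM^{-1/2}=C2^{-i/80}.
$$
This is summable, and (b) follows. \qed

\section{Log-Kronecker flows}

\subsection{Proof of Corollary \ref{cor:ex}}\label{sec:ex}

By Theorems \ref{main-1} and \ref{main-2}(a), it suffices to check Definition \ref{def:lk}.

(1) Quasi-ellipticity \cite{DK} provides sets $N_i$ with $\nu(N_i)\to1$ and numbers $b_i\to\infty$, $a_i=o(b_i)$, with the following property. For every $\epsilon>0$ there is a set $Z$ with $\nu(Z)>1-\epsilon$ such that, for large $i$ and $y,y'\in N_i$, some $t\in[0,a_i]$ satisfies $d(K_sy,K_{s-t}y')<\epsilon$ whenever $s\in[0,b_i]$ and $K_sy\in Z$. Take $F\equiv-t$. By the ergodic theorem, the measure of $U(b_i,3\epsilon)$ tends to $1$.

(2) Positive local rank means that there is $c>0$ with the following property. For every finite partition $\cQ$ and every $\epsilon>0$, there are towers $\bigcup_{0\le t<h}K_tA$ of measure at least $c$ and arbitrarily large height $h$, such that the $\cQ$-names on $[0,h)$ of any two points of $A$ agree outside a set of measure $\epsilon h$. Take $\cQ$ of diameter less than $\epsilon$. Any two points in the lower half of the tower form a pair in $U(h/2,4\epsilon)$, with $F$ equal to the difference of their heights.

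(3) Let $\Theta$ be an exchange of $k$ intervals. Normalize $\int\psi=1$, which is a linear change of time, and use the product metric truncated at $1$. Inducing on a short interval splits $[0,1)$, up to a null set, into at most $k+2$ towers whose levels are translates of an interval \cite[Chapter 5]{CFS}. So there are such towers, with base $I$ of length $\delta$ and with arbitrarily large height $n$, for which $1/(k+2)\le n\delta\le1$. For $u,u'\in I$ put
$$
\Delta(u,u')=\sum_{j<n}|\psi(\Theta^ju)-\psi(\Theta^ju')|.
$$
The levels are disjoint, so the mean of $\Delta$ over $I\times I$ is at most
$$
2\omega_\psi(\delta)/\delta\le2(k+2)\,n\,\omega_\psi(1/n)=o(n/\log n).
$$

Let $R=n/2$, and let $y,y'$ lie above $x=\Theta^iu$ and $x'=\Theta^{i'}u'$, where $0\le i,i'\le n/8$. For $0\le j\le n$ let $t_j$ be the time at which the orbit of $y$ passes through $(\Theta^ju,0)$, and define $t'_j$ likewise. By the ergodic theorem and Markov's inequality, outside a set of pairs $(x,x')$ of measure $o(1)$ we have
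$$
t_0,t'_0\in[-n/4,0],\qquad t_n>R,\qquad\Delta(u,u')\le\epsilon R/\log R.
$$
Put $F=t'_j-t_j$ on $[t_j,t_{j+1})$. Then $\Var F\le\Delta$ and $|F(0)|\le n/4+\Delta\le R$. Outside a set of $s\in[0,R]$ of measure at most $\Delta$, the points $K_sy$ and $K_{s+F(s)}y'$ have the same height and lie above the same level of the tower. So $(y,y')\in U(R,\epsilon)$ when $n$ is large. The measure of these pairs $(x,x')$ is bounded below. Since $\psi>0$, so is the measure of the pairs $(y,y')$ above them.

It remains to check \eqref{eq:dini} for the listed flows. It holds for H\"older functions and for functions of bounded variation, which covers the reparametrizations and the translation flows. Suppose that $\psi$ is $C^1$ off a finite set $E$ and $|\psi'(x)|\le C\operatorname{dist}(x,E)^{-1-\gamma}$ with $\gamma\in(0,1)$. Then $\omega_\psi(\delta)=O(\delta^{1-\gamma})$. This covers logarithmic singularities (Arnold flows) and all integrable power singularities (Kochergin flows). \qed

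\subsection{Proof of Theorem \ref{main-2}(b)}

We first show that a loss at every scale, as in Lemma \ref{lem:levy}, is unavoidable.

\begin{lemma}\label{lem:porous}
Let $B,B'$ be Brownian motions coupled in any way, let $\eta>0$ be small and let $T\ge1$. Let $E\subset[0,T]$ be a random measurable set such that
$$
|B'_t-B'_u|\ge(1+\eta)|B_t-B_u|-5\qquad\text{for all }t,u\in E.
$$
Then
$$
\frac{\E|E|}T\le C\eta+C\exp\Big(-\frac{c\,\eta\log T}{\log^2(1/\eta)}\Big).
$$
\end{lemma}

\begin{proof}
Let $J=\lceil\eta^{-5}\rceil$ and $\Lambda=\log(1/\eta)$. Divide $[0,T]$ into $J^2$ equal children, and repeat this for $n=\lfloor\log T/(2\log J)\rfloor$ generations. Consider an interval whose children have length $h\ge1$ and left endpoints $t_j$. Put
$$
\zeta_j=\frac{|B_{t_{j+J}}-B_{t_j}|}{\sqrt{Jh}},\qquad0\le j<J^2-J,
$$
and define $\zeta'_j$ in the same way from $B'$. Let $b=\sqrt{2/\pi}$. Call the interval \emph{regular} if the following conditions hold for $B$ and for $B'$:
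\begin{itemize}
\item the average of the $\zeta_j$ is within $\eta/10$ of $b$;
\item all the $\zeta_j$ are at most $\Lambda$;
\item the oscillation of the path on each child is at most $\Lambda\sqrt h$.
\end{itemize}
The average has mean $b$ and variance $O(1/J)$. By Chebyshev's inequality and Gaussian tail bounds, an interval is irregular with probability at most $C\eta$.

Suppose that in a regular interval a proportion $q$ of the children are disjoint from $E$. If the children $j$ and $j+J$ both meet $E$, then $\zeta'_j\ge(1+\eta)\zeta_j-11\Lambda/\sqrt J$. The other indices form a proportion at most $3q$, and for them $\zeta'_j\ge(1+\eta)\zeta_j-2\Lambda$. Averaging gives
$$
b+\eta/10\ge(1+\eta)(b-\eta/10)-6q\Lambda-11\Lambda/\sqrt J.
$$
Hence $q\ge q_0:=\eta/(12\Lambda)$.

Fix the paths and $E$, and choose a uniform point of $[0,T]$ by descending the tree. At each regular interval it enters a child disjoint from $E$ with probability at least $q_0$. So the points of $E$ with at least $n/2$ regular ancestors have measure at most $(1-q_0)^{n/2}T$. By Markov's inequality, the points with more than $n/2$ irregular ancestors have expected measure at most $C\eta T$.
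\end{proof}

\emph{The flow.} Fix $\theta'$ with $\max(\theta,0)<\theta'<1$ and put
$$
m_i=2^{i^2},\qquad q_i=2^{m_i},\qquad\ell_i=\sqrt{q_i},\qquad\eta_i=m_{i+1}^{-\theta'}.
$$
Divide $\Z/q_{i+1}\Z$ into consecutive \emph{cells} of length $\ell_i$. For large $i$ there is a function $\xi_i:\Z/q_{i+1}\Z\to\{0,\dots,i^2-1\}$, constant on cells, such that
\begin{itemize}
\item[($*$)] for every nonzero multiple $z$ of $\ell_i$ in $\Z/q_{i+1}\Z$, among any $m_{i+1}^2$ consecutive cells, the proportion on which $\xi_i(x+z)=\xi_i(x)$ is at most $2/i^2$.
\end{itemize}
Indeed, choose the values on the cells independently and uniformly. Fix $z$ and a run of $m_{i+1}^2$ cells. The graph which joins each of these cells to its translate by $z$ has no cycles, since the run is too short to contain a coset of a nontrivial subgroup. So the coincidences are independent events of probability $i^{-2}$. By Hoeffding's inequality, ($*$) fails with probability at most $q_{i+1}^2\exp(-2m_{i+1}^2/i^4)<1$.

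Let $(K_t)$ be the special flow over the odometer $x\mapsto x+1$ on the $2$-adic integers, under the continuous roof function
$$
\psi(x)=1+\sum_{i\ge i_0}\eta_i\,\xi_i(x\bmod q_{i+1}).
$$
We use the product metric truncated at $1$. Take $i_0$ so large that $\psi\le2$ and $\sum_{j>i}j^2\eta_j\le\eta_i/2$ for all $i\ge i_0$. Then for $z\equiv0\pmod{q_i}$,
\begin{equation}\label{eq:slope}
\big|\psi(x+z)-\psi(x)-\eta_i(\xi_i(x+z)-\xi_i(x))\big|\le\eta_i/2.
\end{equation}
The flow is ergodic. The residue classes modulo $n=q_{i+1}$ form a tower, and by \eqref{eq:slope} it satisfies $\Delta\le n\eta_i/2=o(n/(\log n)^\theta)$. So the argument for case (3) in Section \ref{sec:ex} verifies Definition \ref{def:lk} with $(\log R)^\theta$ in place of $\log R$.

\emph{The flow is not diffusively elliptic.} We apply Lemma \ref{lem:obstr}, for large $i$, with $T_i=q_i^{3/2}=\ell_i^3$ and with $Z_i$ the set of pairs whose base points are congruent modulo $q_i$. In a Brownian coupling, let $X_t,X'_t$ be the base points of $Y_t,Y'_t$. Their laws have density at most $2$ with respect to Haar measure. The difference $X_t-X_u$ is an integer of absolute value at most $|B_t-B_u|+1$.

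With probability $1-o(1)$, both motions stay within $q_i^{7/8}$ of the origin until time $T_i$. A visit to $Z_i$ then forces $X'_0-X_0$ to be within $2q_i^{7/8}+2$ of $0$ modulo $q_i$. This has probability $o(1)$, so condition (ii) holds.

For condition (i), consider a time interval of length $T_i$. Except with probability $Cq_i^{-1/2}$, both motions stay within $q_i/10$ of their initial values. Then $X'_t-X_t$ takes the same value $z$ at all visits to $Z_i$ during this interval. We may assume that $z\not\equiv0\pmod{q_{i+1}}$, since otherwise there are no visits to $Z_i\setminus Z_{i+1}$. We split the visits into two kinds.

Consider first the visits with $\xi_i(X_t+z)=\xi_i(X_t)$. By ($*$), at these times $B_t$ lies in a set of measure at most $Ci^{-2}(\rho+m_{i+1}^2\ell_i)$, where $\rho$ is the oscillation of $B$ on the interval. We have $m_{i+1}^2\ell_i\le\sqrt{T_i}$ for large $i$. By \eqref{eq:loc} and the Cauchy--Schwarz inequality, the expected proportion of such times is at most $C/i^2$.

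For the visits with $\xi_i(X_t+z)\ne\xi_i(X_t)$, divide the time interval into subintervals of length $\ell_i$. On each of them, $X_t$ stays in a single cell except with probability $C\ell_i^{-1/4}$. Suppose that it does, and that the subinterval contains a visit of this kind. By \eqref{eq:slope} and $\psi\le2$, one of the inequalities
$$
\psi(x+z)\ge(1+\eta_i/4)\psi(x),\qquad\psi(x)\ge(1+\eta_i/4)\psi(x+z)
$$
holds throughout the cell. For two such visits $t,u$, the displacement $|B_t-B_u|$ is within $2$ of the sum of $\psi(x)$ over the base points from $X_u$ to $X_t$. Likewise $|B'_t-B'_u|$ is within $2$ of the corresponding sum of $\psi(x+z)$. So Lemma \ref{lem:porous} applies to $(B,B')$ or to $(B',B)$, with $\eta=\eta_i/4$ and $T=\ell_i$.

Now $\eta_i\log\ell_i\ge c\,2^{i^2-\theta'(i+1)^2}$ grows faster than any power of $i$, while $\log(1/\eta_i)=O(i^2)$. Hence the visits of the second kind also occupy an expected proportion at most $C/i^2$. Condition (i) holds with $e_i=C/i^2$, and Lemma \ref{lem:obstr} completes the proof. \qed

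\end{document}
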